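\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\arraystretch}{1.25}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\V}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\bh}{\mathbf h}
\newcommand{\m}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
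\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Jordan partitions in irreducible representations]{Jordan partitions of nilpotent elements\\ in irreducible modular representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group in characteristic $p$, where $p$ exceeds a constant depending only on the root system. We determine the Jordan canonical form of every nilpotent element of the Lie algebra of $G$ on every irreducible $G$-module. There is no restriction on the nilpotent orbit or on the highest weight. The answer is a formula of Weyl type, built from the Kazhdan--Lusztig cell attached to the orbit. Its ingredients do not depend on $p$, so one finite table for each root system covers all large primes and all highest weights.
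\end{abstract}

\maketitle
\centerline{AMS Subject Classification (2020): 20G05, 17B50, 15A21, 20C08}

\section{Introduction}\label{S:Intro}

Let $G$ be a semisimple algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Let $e$ be a nilpotent element of its Lie algebra $\g$, and let $L$ be an irreducible $G$-module. The sizes of the Jordan blocks of $e$ on $L$ form the \emph{Jordan partition} of $e$ on $L$. If $G=\SL_r\times\SL_s$, the element $e$ is regular, and $L$ is the tensor product of the natural modules, then this is the partition $\lambda(r,s,p)$ which describes a tensor product of two Jordan blocks and goes back to Green~\cite{Gre}. Glasby, Praeger and Xia~\cite{GPX}, motivated by representations of algebraic groups, showed that when $r$ is fixed a single finite table gives $\lambda(r,s,p)$ for all $s$ and $p$. Here we ask for the Jordan partition of an arbitrary $e$ on an arbitrary $L$.

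In characteristic zero one places $e$ in a copy of $\mathfrak{sl}_2$ and reads the answer from the character of $L$. This still works when the weights of $L$ are small compared with~$p$. It fails in general, since two blocks of sizes $r$ and $p-r$ can have the same weights as one block of size~$p$. Jordan partitions of nilpotent or unipotent elements are known on particular modules, such as the minimal and adjoint modules~\cite{La,Ste,Ko}. For general highest weights there are results on the largest block~\cite{Su}, on the sizes which occur for certain elements~\cite{OS}, and on whether any block has size less than $p$~\cite{DNP}. For \emph{regular} $e$, Baine, Fell, Romanov, Sherman and Williamson~\cite{BFRSW} relate the blocks to the minimal tilting complexes studied by Gruber~\cite{Gru}. We know of no earlier formula that covers the other orbits.

We solve the problem for all $e$ and $L$ when $p$ is large compared with the root system. As with Lusztig's character formula, on which we rely, the bound on $p$ is independent of the highest weight. We do not make it explicit. Our result for unipotent elements of $G$ is only partial, see Section~\ref{S:Ex}.

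From now on $G$ is simple and simply connected, with weight lattice $X$, root system $R$, Weyl group $W$ and longest element $w_0$. Let $\rho$ be half the sum of the positive roots. The affine Weyl group $W_a=W\ltimes\Z R$ acts on $E=X\otimes\R$. Its simple reflections are the reflections in the walls of
\[
  C=\{\xi\in E\mid 0<\langle\xi,\alpha^\vee\rangle<1\text{ for all positive roots }\alpha\}.
\]
Let $W^+$ be the set of $w\in W_a$ for which $wC$ is dominant. Put $\xi_\lambda=(\lambda+\rho)/p$, define $w\cdot\lambda$ by $\xi_{w\cdot\lambda}=w\xi_\lambda$, and let $\Lambda=\{\lambda\in X\mid\xi_\lambda\in\overline C\}$. Each irreducible module is $L(w\cdot\lambda)$ for some $w\in W^+$ and $\lambda\in\Lambda$. In this notation we always take $w$ of minimal length.

Let $e\neq0$. We may assume that $e$ is distinguished in the Lie algebra of a standard Levi subgroup $H$. For large $p$ there is a homomorphism $\phi\colon\SL_2\to H$ whose differential sends $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ to $e$. Its restriction to the diagonal torus is a cocharacter $h\in E^*$ which is independent of $p$ and takes even values on the roots of $H$, see~\cite{Se,Mc}. Let $Z$ be the connected centre of $H$, and let $\z\subseteq E^*$ be the real span of its cocharacters. For $z\in\z$ we write
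\[
  \gamma=z+\pi\sqrt{-1}\,h.
\]

\begin{definition}\label{D:}
We attach the following data to $e$. Only (a) involves $p$.
\begin{itemize}
\item[(a)] Decompose a $G$-module $M$ into Jordan blocks $B$ for $e$, each generated by a weight vector for $h$ and $Z$. Let $r(B)$ be the size of $B$, let $\nu(B)$ be its $Z$-weight, and let its \emph{centre} $c(B)$ be the mean of its $h$-weights. The \textbf{Jordan character} of $M$ is
\[
  \J(M)=\sum_{r(B)<p}\frac{\sin(\pi r(B)/p)}{\sin(\pi/p)}\;v^{c(B)/p}\,\exp\bigl(\langle\nu(B),z\rangle/p\bigr),
\]
a function of an indeterminate $v$ and of $z\in\z$.

\item[(b)] Lusztig~\cite{Lu} attaches to the orbit of $e$ a two-sided cell of $W_a$. Its intersection $\Gamma$ with $W^+$ is a right cell~\cite{LX}, the \textbf{canonical cell} of $e$. Let $\mu(x,y)=\mu(y,x)$ be the Kazhdan--Lusztig $\mu$-function, and let $n_{y,x}(v)$ be the antispherical polynomials of~\cite{So}. The \textbf{base point} $d$ is the element $x\in\Gamma$ for which $n_{1,x}$ vanishes to the least order at $v=0$.

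\item[(c)] For a simple reflection $s$, define an operator $\beta_s$ on the free $\Z[v^{\pm1}]$-module with basis $\Gamma$ by
\[
  x\beta_s=(v+v^{-1})x\quad\text{if }xs>x,\qquad
  x\beta_s=\sum_{y\in\Gamma,\ ys>y}\mu(x,y)\,y\quad\text{if }xs<x.
\]
The \textbf{multiplicity vectors} $\m_w=\sum_{x\in\Gamma}m_{w,x}(v)\,x$, for $w\in W^+$, are given by $\m_1=d$ and
\begin{equation}\label{E:rec}
  \m_{ws}=\m_w\beta_s-\sum_y\mu(w_0y,w_0w)\,\m_y\qquad(w<ws\in W^+).
\end{equation}
The sum is over $y\in W^+$ with $y<w$ and $w_0ys<w_0y$.

\item[(d)] Let $\HH_\gamma$ be the space of smooth complex functions on $E$ on which each $W$-invariant differential operator with constant coefficients has the same eigenvalue as it has on $\exp\langle\xi,\gamma\rangle$. This space has dimension $|W|$, is stable under $W_a$, and affords the regular representation of $W$, see~\cite{St1}. Its $W$-antisymmetric elements are the multiples of the \textbf{Weyl numerator}
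\[
  A_\gamma(\xi)=\sum_{w\in W}\det(w)\exp\langle w\xi,\gamma\rangle\prod_{\alpha>0,\ \langle\alpha,\gamma\rangle=0}\langle w\xi,\alpha^\vee\rangle.
\]
\end{itemize}
\end{definition}

Our proofs will show that $d$ is unique, that the sums in (c) are finite, and that the recursion~\eqref{E:rec} is consistent. The value of $\J(L)$ at $v=-1$ is a specialization of the ordinary character. The whole function $\J(L)$ determines all the blocks of size less than $p$, by a simple rule (Lemma~\ref{L:read}), and the remaining blocks have size $p$. To compute $\J(L)$ we need one numerator for each element of the cell.

\begin{theorem}\label{T:Sigma}
For each $z\in\z$ there is a unique family $(\Sigma_x)_{x\in\Gamma}$ in $\HH_\gamma$ such that $\Sigma_d=A_\gamma$ and, for all $x\in\Gamma$ and all simple reflections $s$,
\begin{equation}\label{E:Sigma}
  \Sigma_x(s\xi)=
  \begin{cases}
    -\Sigma_x(\xi)&\text{if $xs>x$,}\\
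    \Sigma_x(\xi)+\sum_{y\in\Gamma,\ ys>y}\mu(x,y)\,\Sigma_y(\xi)&\text{if $xs<x$.}
  \end{cases}
\end{equation}
Each $\Sigma_x$ is determined by a finite set of these equations, independent of $z$.
\end{theorem}

Our main result is the following formula.

\begin{theorem}\label{T:main}
Let $w\in W^+$, and suppose that $p$ exceeds a constant depending only on $R$ and $w$. Then for every nonzero nilpotent $e$ and every irreducible module $L(w\cdot\lambda)$,
\[
  \J\bigl(L(w\cdot\lambda)\bigr)=\sum_{x\in\Gamma}m_{w,x}(v)\,
  \frac{\Sigma_x\bigl((\lambda+\rho)/p\bigr)}{A_\gamma(\rho/p)}.
\]
The coefficients of the Laurent polynomials $m_{w,x}(v)$ are nonnegative.
\end{theorem}

By Steinberg's tensor product theorem only finitely many $w$ matter, and this removes the dependence on $w$.

\begin{theorem}\label{T:finite}
For each root system there is a constant $p_0$, and a finite table of polynomials $m_{w,x}$ and functions $\Sigma_x$, with the following property. For all $p\geq p_0$, the table and Lusztig's character formula give the Jordan canonical form of every element of $\g$ on every irreducible $G$-module.
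\end{theorem}

\begin{table}[!ht]
\caption{Multiplicity vectors of the restricted alcoves, for $e$ of type $(n-1,1)$ in $\mathfrak{sl}_n$.}\label{Tab}
\begin{tabular}{|c|l|l|}\hline
$n$&$w$&$\m_w$\\ \hline
$3,4$&$1$&$x_0$\\
$3,4$&$s_0$&$x_1+x_{-1}$\\
$4$&$s_0s_1$&$x_2+(v+v^{-1})x_{-1}$\\
$4$&$s_0s_3$&$x_{-2}+(v+v^{-1})x_1$\\
$4$&$s_0s_1s_3$&$(v+v^{-1})(x_2+x_0+x_{-2})$\\
$4$&$s_0s_1s_3s_2$&$(v+v^{-1})(x_3+x_1+x_{-1}+x_{-3})+(v^2+1+v^{-2})x_0$\\ \hline
\end{tabular}
\end{table}

Table~\ref{Tab} is a sample, in which $\Gamma=\{x_j\mid j\in\Z\}$. It is read as follows (see Section~\ref{S:Ex}). Suppose that $\xi_\lambda\in C$. Put $a_i=\langle\lambda+\rho,\alpha_i^\vee\rangle$ for $1\leq i<n$, and $a_0=p-a_1-\dots-a_{n-1}$. Let $\lambda^{(j)}$ be the weight obtained on replacing each $a_i$ by $a_{i+j}$, with indices modulo $n$. The module $L(\lambda^{(j)})$ is tilting, so its blocks are found from Weyl's character formula. To get the blocks of size less than $p$ on $L(w\cdot\lambda)$, take $m_{w,x_j}(1)$ copies of those on $L(\lambda^{(j)})$ for each $j$, and change each size $r$ to $p-r$ if $\ell(w)+j(n-1)$ is odd. For instance, let $n=3$, $w=s_0$ and $(a_0,a_1,a_2)=(1,a,b)$. The modules $L(\lambda^{(\pm1)})$ are symmetric powers, with blocks $1,\dots,b$ and $1,\dots,a$. Hence on $L(a,b)$, where $a+b=p-1$, the blocks of size less than $p$ are $p-1,\dots,p-b$ and $p-1,\dots,p-a$.

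Section~\ref{S:Basic} expresses Jordan blocks as the cohomology of a complex of tilting modules, as is done in~\cite{BFRSW} for regular $e$. In that case the differentials of a minimal complex contribute nothing, but for other orbits they do. Section~\ref{S:Split} finds a tilting module which splits the differentials. The use of splitting objects comes from~\cite{BEO}; the link between tensor ideals and cells is due to Ostrik~\cite{Os}, and closely related quotient categories for quantum groups are studied in~\cite{CEO}. Section~\ref{S:Par} computes the cohomology by a parity argument, which resembles the treatment of the Duflo--Serganova functor in~\cite{HW}. Section~\ref{S:Wt} uses coherent continuation to find the dependence on $\lambda$, and proves the three theorems.

\section{Notation and basic results}\label{S:Basic}

All modules are finite-dimensional, and~\cite[Part~II]{Ja} is our reference for standard facts. The category $\T$ of tilting $G$-modules is closed under tensor products, duals and summands, and its objects are determined by their characters. Its bounded homotopy category is equivalent to the bounded derived category of $G$-modules. For $x\in W^+$ let $T_x$ and $L_x$ be the indecomposable tilting module and the irreducible module of highest weight $x\cdot0$. Thus $T_1=L_1=k$.

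For $\lambda,\lambda'\in\Lambda$ let $\theta_\lambda^{\lambda'}$ be the translation functor, taken to be zero outside the linkage class of~$\lambda$. It is a summand of the functor of tensoring with a tilting module, and is adjoint on both sides to $\theta_{\lambda'}^\lambda$. We have $L(w\cdot\lambda)=\theta_0^\lambda L_w$. The wall-crossing functor is $\Theta_s=\theta_\lambda^0\theta_0^\lambda$, where $\lambda$ has stabilizer $\{1,s\}$.

We need a convention on sizes. Fix a $W$-invariant norm on $E$, and let $\T(n)$ consist of the tilting modules whose weights have norm at most $np$. Call a weight or a module \emph{bounded} if the norms concerned are at most $np$ for a constant $n$ that is independent of $p$, $\lambda$ and $z$. Duals, tensor products and translations of bounded modules are bounded. A bounded module is represented by a finite complex of bounded tilting modules. The elements $y\in W_a$ for which some $y\cdot\lambda$, with $\lambda\in\Lambda$, has a given bound lie in a finite set independent of $p$. Each argument below therefore involves a fixed finite subset of $W_a$, and $p$ is assumed large enough for this subset.

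We quote three known results.

\begin{theorem}\label{T:known}
Let $x,y,w$ lie in a fixed finite subset of $W^+$, and let $p$ be large.
\begin{itemize}
\item[(a)] The spaces $\Hom_G(T_x,T_y)$ have gradings, compatible with composition, with graded dimensions $\sum_un_{u,x}n_{u,y}$. In particular, all degrees are nonnegative and degree zero is spanned by the identity maps. Also $\Theta_sT_y\cong T_y\oplus T_y$ if $ys<y$, and
\[
  \Theta_sT_y\cong\bigoplus_{u\in W^+,\ us<u}T_u^{\oplus\mu(u,y)}\qquad\text{if $ys>y$.}
\]
\item[(b)] A nonzero nilpotent element has a block of size less than $p$ on $T_x$ if and only if it lies in the closure of the orbit attached to the two-sided cell of $x$.
\item[(c)] If $w<ws\in W^+$, then the adjunction maps $L_w\to\Theta_sL_w\to L_w$ are injective and surjective respectively, and form a complex. Its middle cohomology is $L_{ws}\oplus\bigoplus_yL_y^{\oplus\mu(w_0y,w_0w)}$, with $y$ as in~\eqref{E:rec}.
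\end{itemize}
\end{theorem}

\begin{proof}
Riche and Williamson~\cite{RW} identify the tilting modules in the principal block with the antispherical category, with its grading forgotten; the categorical action which they assume is constructed in~\cite{BR}. Graded dimensions in that category are given by the antispherical $p$-Kazhdan--Lusztig polynomials~\cite{RW,LW}. For a fixed element these are the ordinary polynomials when $p$ is large~\cite{JW}. This gives~(a). Part~(b) is Humphreys' conjecture, proved for large $p$ in~\cite{AHR}, combined with the description of support varieties in~\cite{FP}. Part~(c) is a consequence~\cite{An}, \cite[II.C]{Ja} of Lusztig's character formula, which holds for large $p$~\cite{AJS,Fi}.
\end{proof}

A $G$-module is a module for $k[e]/(e^p)$, graded by the weights of $h$ and $Z$. Let $F$ denote restriction to the \emph{stable} category of such graded modules, in which blocks of size $p$ are zero. This is a tensor functor, and it extends to a triangulated functor on the derived category. The shift $[-1]$ becomes the Heller operator $\Omega$. It turns a block of size $r$ and centre $c$ into a block of size $p-r$ and centre $c+p$, so it multiplies $\J$ by $v$. Let $\V$ be the full subcategory of sums of blocks with centre $0$. For a $G$-module $M$ put
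\[
  \ch_\gamma M=\sum_{\nu\in X}\dim M_\nu\,\exp\bigl(\langle\nu,\gamma\rangle/p\bigr).
\]

\begin{lemma}\label{L:F}
\begin{itemize}
\item[(a)] The category $\V$ is semisimple, and $\Hom(\Omega^iU,\Omega^jV)=0$ for $U,V\in\V$ and $i<j$.
\item[(b)] If $V\in\T$, then $FV\in\V$ and $\J(V)=\ch_\gamma V$. This number is positive unless $FV=0$. Moreover $\J$ is multiplicative on $\V$.
\item[(c)] If $M$ is represented by a finite complex $V^\bullet$ of tilting modules, then
\[
  FM\cong\bigoplus_i\Omega^iH^i(FV^\bullet),\qquad\text{and so}\qquad \J(M)=\sum_iv^i\J\bigl(H^i(FV^\bullet)\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Consider a nonzero graded map $B\to B'$ between blocks. It is nonzero on the generator of $B$, and its image contains the socle of $B'$. So the lowest and the highest $h$-weights of $B$ are at least those of $B'$. Hence $c(B)\geq c(B')$, with equality only if the map is an isomorphism.

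(b) The tilting modules with fundamental highest weights have $h$-weights bounded independently of $p$, so they restrict to tilting modules for $\SL_2$. Every indecomposable in $\T$ is a summand of a tensor product of these, and so also restricts to a tilting module. An indecomposable tilting $\SL_2$-module of highest weight $n$ is a single block with centre $0$ if $n\leq p-2$, and is free over $k[e]/(e^p)$ otherwise. Thus $FV\in\V$, and $\V$ is closed under tensor products. A block of size $p$ contributes $0$ to $\ch_\gamma$, and a block with centre $0$ contributes equally to $\ch_\gamma$ and to $\J$. The other claims follow.

(c) Write $\partial^n$ for the differentials of $FV^\bullet$, and $H^i$ for its cohomology. Let $V^{\geq n}$ be the subcomplex of terms of degree at least $n$. We show by descending induction that
\[
  F(V^{\geq n})\cong\Omega^n\ker\partial^n\oplus\bigoplus_{i>n}\Omega^iH^i,
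\]
in such a way that the projection to $\Omega^nFV^n$ is the inclusion on the first summand. Now $F(V^{\geq n-1})$ is the cone of a map $\Omega^nFV^{n-1}\to F(V^{\geq n})$. By~(a) its components in $\Omega^iH^i$ vanish for $i>n$, so the remaining component is $\pm\Omega^n\partial^{n-1}$. As $\V$ is semisimple, the cone of this component is $\Omega^{n-1}\ker\partial^{n-1}\oplus\Omega^nH^n$, with the required projection.
\end{proof}

\begin{lemma}\label{L:read}
Let $L$ be irreducible, with known highest weight. Then $\J(L)$ determines the number of blocks of each size $r<p$, centre and $Z$-weight.
\end{lemma}

\begin{proof}
For each centre $c$ and $Z$-weight $\nu$, the function $\J(L)$ determines the sum of the numbers $[r]=\sin(\pi r/p)/\sin(\pi/p)$ over the corresponding blocks. Two weights of $L$ which agree on $Z$ differ by an integral combination of roots of $H$, so their values on $h$ have the same parity. This parity depends only on $\nu$ and the highest weight. It equals the parity of $r-1+c$, so the parity of $r$ is known. For odd $r$ we have $[r]=\sum_{|j|<r/2}\omega^j$, where $\omega=\exp(2\pi\sqrt{-1}/p)$. Hence $[1],[3],\dots,[p-2]$ are linearly independent over $\Q$. So are $[2],[4],\dots,[p-1]$, because $[p-r]=[r]$.
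\end{proof}

\section{A splitting module}\label{S:Split}

If $f$ is a map and $V$ is a module, we write $f\otimes V$ for $f\otimes\mathrm{id}_V$. For maps $f\colon U\to k$ and $f'\colon V\to k$ we have $f'\circ(f\otimes V)=f\otimes f'=f\circ(U\otimes f')$. Therefore
\begin{equation}\label{E:fac}
  \text{if $f\otimes V$ is a split surjection, then every map $V\to k$ factors through $f$.}
\end{equation}

\begin{proposition}\label{P:eps}
The base point $d$ exists and is unique. Put $D=T_d$. Given $m$, for all large $p$ there is a map $\eps\colon D\to k$ such that $F\eps\neq0$, the map $\eps\otimes D$ is a split surjection, and $\eps$ factors through every $f\colon V\to k$ with $V\in\T(m)$ and $Ff\neq0$.
\end{proposition}

\begin{proof}
Fix $c\in\Gamma$, and let $\St$ be the Steinberg module. Choose $m_0\geq m$ so that $\T(m_0)$ contains $\St\otimes\St$ and $T_c\otimes T_c^*$ for all $p$. Let $N$ bound the degrees of the finitely many polynomials $n_{1,x}$ for which $T_x$ can lie in $\T(m_0)$. Put $m_j=2^jm_0$, and let $p$ be large enough for $\T(m_{N+1})$.

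We first show that a nonzero homogeneous map $f\colon T_x\to k$, with $T_x\in\T(m_{N+1})$, has degree at most $N$. The module $\St\otimes\St$ is projective for the Frobenius kernel $G_1$. So $f$ induces a surjection from $\Hom_{G_1}(\St\otimes\St,T_x)$ to $\Hom_{G_1}(\St\otimes\St,k)$. The former is the Frobenius twist of a module whose weights are bounded independently of $p$, so it is semisimple. Taking $G$-invariants, we see that the evaluation map $\St\otimes\St\to k$ factors through $f$. Hence $fg\neq0$ for some summand $T_y$ of $\St\otimes\St$ and some homogeneous $g\colon T_y\to T_x$. Thus $\deg f\leq\deg fg\leq N$.

Let $a_j$ be the largest degree of a homogeneous $f\colon T_x\to k$ with $T_x\in\T(m_j)$ and $Ff\neq0$. Then $0\leq a_0\leq\dots\leq a_{N+1}\leq N$, so $a_j=a_{j+1}$ for some $j\leq N$. Let $\eps\colon T_b\to k$ be a map which attains $a_j$.

Suppose that $f\colon V\to k$ has $V\in\T(m_j)$ and $Ff\neq0$. As $\V$ is semisimple, $Ff$ and $F\eps$ are split surjections. So $F$ does not kill $f\otimes\eps=\eps\circ(f\otimes T_b)$. Hence $F(\eps g)\neq0$, where $g$ is the restriction of $f\otimes T_b$ to some summand $T_y$ of $V\otimes T_b$. Since $T_y\in\T(m_{j+1})$ and $a_{j+1}=a_j$, the map $g$ has a nonzero component of degree zero. So $g$ is an isomorphism, and $f\otimes T_b$ is a split surjection. By~\eqref{E:fac}, $\eps$ factors through $f$. The case $f=\eps$ shows that $\eps\otimes T_b$ splits.

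It remains to identify $b$. We have $FT_c\neq0$ by Theorem~\ref{T:known}(b), so we may take $f$ to be the evaluation map of $T_c$. Then $T_b$ is a summand of $T_c\otimes T_c^*\otimes T_b$, and so any nilpotent element acting freely on $T_c$ acts freely on $T_b$. Also $FT_b\neq0$. Theorem~\ref{T:known}(b) now gives $b\in\Gamma$. In particular, $n_{1,x}\neq0$ for some $x\in\Gamma$.

Let $d\in\Gamma$ be any element for which $n_{1,d}$ has the least order of vanishing. Now $\Gamma$ is a right cell, and $b$ lies in a finite set independent of $p$. So, by Theorem~\ref{T:known}(a), for large $p$ the module $T_d$ is a summand of a module obtained from $T_b$ by wall-crossing functors. It is therefore a summand of $T_b\otimes V$ for some $V\in\T$, and so $\eps\otimes T_d$ splits. By~\eqref{E:fac}, a nonzero map $T_d\to k$ of least degree is $\eps g$ for some homogeneous $g\colon T_d\to T_b$. The choice of $d$ gives $\deg g\leq0$, whence $d=b$. This applies to any two choices of $d$ at once, so $d$ is unique.
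\end{proof}

From now on, $m$ is so large that $U\otimes V^*\in\T(m)$ for all the bounded tilting modules $U,V$ in the argument at hand. This is not circular, since $d$ does not depend on $m$.

A \emph{sieve} is a family of subspaces $\K(V)\subseteq\Hom_G(V,k)$, for all $V\in\T$, which is closed under precomposition. The maps killed by $F$ form a sieve. By Zorn's lemma it lies in a sieve $\K$ which is maximal subject to $\eps\notin\K$. For $g\colon U\to V$ let $g^\flat\colon U\otimes V^*\to k$ be the corresponding map. If $g'$ is obtained from $g$ by composing or tensoring with other maps, then $(g')^\flat$ factors through $g^\flat$. So the maps $g$ with $g^\flat\in\K$ form a tensor ideal of $\T$. Let $\Tb$ be the quotient. It is a Krull--Schmidt category, whose indecomposable objects are those of $\T$ that remain nonzero.

\begin{lemma}\label{L:split}
\begin{itemize}
\item[(a)] A map $g$ between bounded tilting modules is zero in $\Tb$ if and only if $Fg=0$.
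\item[(b)] In $\Tb$, the map $\eps$ factors through every nonzero map to $k$.
\item[(c)] For every map $g$ in $\Tb$ there is a map $g'$ with $D\otimes g=(D\otimes g)\,g'\,(D\otimes g)$. Hence $D\otimes g$ is the direct sum of an isomorphism and a zero map.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $Fg=0$, then $Fg^\flat=0$, so $g^\flat\in\K$. If $Fg\neq0$, then $Fg^\flat\neq0$. Thus $\eps$ factors through $g^\flat$, and $g^\flat\notin\K$.

(b) If $f\notin\K$, then the sieve generated by $\K$ and $f$ contains $\eps$.

(c) We use Cramer's rule. Let $g\colon U\to V$. Put $Y_n=U^{\otimes n}\otimes(V^*)^{\otimes n}$, and define $\Delta_n\colon Y_n\to k$ by
\[
  \Delta_n(u_1\otimes\dots\otimes u_n\otimes l_1\otimes\dots\otimes l_n)=\det\bigl(l_i(gu_j)\bigr).
\]
Then $\Delta_0=\mathrm{id}_k\notin\K$, while $\Delta_n=0$ for $n>\dim U$. Choose $n$ with $\Delta_n\notin\K$ and $\Delta_{n+1}\in\K$. (The module $Y_n$ need not be bounded.) Let $c_{ij}$ be the cofactors of the matrix above, and define a $G$-map $q\colon Y_n\otimes V\to U$ by
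\[
  q(u_1\otimes\dots\otimes l_n\otimes y)=\sum_{i,j}c_{ij}\,l_i(y)\,u_j.
\]
Expansion along the last row and column shows that, after reordering the factors, $\Delta_{n+1}=\bigl(\Delta_n\otimes g-g\,q\,(Y_n\otimes g)\bigr)^\flat$. So $\Delta_n\otimes g=g\,q\,(Y_n\otimes g)$ in $\Tb$. By~(b), it follows that $\eps\otimes g=g\,q'\,(D\otimes g)$ for some $q'\colon D\otimes V\to U$. Let $\delta\colon D\to D\otimes D$ be a section of $D\otimes\eps$. Tensor the last equation with $D$ on the left, and precompose with $\delta\otimes U$. This gives the claim, with $g'=(D\otimes q')(\delta\otimes V)$.
\end{proof}

\section{Wall-crossing and parity}\label{S:Par}

Let $\PP$ be the full subcategory of $\Tb$ formed by the summands of the objects $D\otimes V$, for $V\in\T$. Note that $\eps\otimes P$ splits for all $P\in\PP$. Let $\A$ be the abelian category of contravariant linear functors $N$, from $\PP$ to vector spaces, for which the sum of $\dim N(P)$ over the indecomposable $P$ is finite. Its simple objects $S_P$ are indexed by these $P$, and $S_P$ has multiplicity $\dim N(P)$ in $N$. For $V\in\T$ let $\iota V$ be the functor $\Hom_{\Tb}(-,V)$ on~$\PP$.

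Call a functor $\Theta$ \emph{admissible} if it is a composite of translation functors and functors $V\otimes-$ with $V\in\T$. Such a functor acts on $\Tb$, preserves $\PP$, and has an admissible left adjoint $\Theta'$. Put $\Theta N=N\circ\Theta'$. This is exact in $N$, and $\Theta\iota V\cong\iota\Theta V$. Natural transformations between admissible functors act through their adjoints, compatibly with this isomorphism. In particular, adjunctions are preserved.

\begin{lemma}\label{L:A}
\begin{itemize}
\item[(a)] If $P\in\PP$ is indecomposable and $(\iota V)(P)\neq0$, then $P$ is a summand of $D\otimes V$. Hence $\iota V\in\A$. Moreover $\iota k=S_D$.
\item[(b)] Admissible functors preserve $\A$. For each $N\in\A$ there is $P_N\in\PP$, unique up to isomorphism, with $D\otimes N\cong\iota P_N$. If $N'\subseteq N$, then $P_N\cong P_{N'}\oplus P_{N/N'}$.
\end{itemize}
\end{lemma}

\begin{proof}
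(a) Let $g\colon P\to V$ be nonzero. Let $\delta$ be a section of $\eps\otimes P$, and take $g'$ as in Lemma~\ref{L:split}(c). Then
\[
  g=(\eps\otimes V)(D\otimes g)\,\delta=g\,a,\qquad\text{where}\qquad a=(\eps\otimes P)\,g'\,(D\otimes g)\,\delta.
\]
The endomorphism $a$ of $P$ is not nilpotent, so it is invertible. As it factors through $D\otimes V$, the first claim follows. In particular, $\iota k$ vanishes on the indecomposables other than $D$. By~\eqref{E:fac}, each map $D\to k$ is $\eps a$ for an endomorphism $a$ of $D$. If $\eps a\neq0$, then $\eps=\eps aa'$ for some $a'$ by Lemma~\ref{L:split}(b), so $a$ is invertible. Thus $(\iota k)(D)$ has dimension one.

(b) For $P\in\PP$ the object $\iota P$ is projective, by Yoneda's lemma. By~(a), every $N\in\A$ is the cokernel of $\iota g$ for a map $g$ in $\PP$. So $\Theta N=\coker\iota(\Theta g)$ lies in $\A$. By Lemma~\ref{L:split}(c), $D\otimes N$ has the form $\iota P_N$. The last claim holds because $D\otimes-$ is exact and its values are projective.
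\end{proof}

For a $G$-module $M$ represented by a complex $V^\bullet$ of tilting modules, put $\bh^iM=H^i(\iota V^\bullet)\in\A$. The functors $\bh^i$ take short exact sequences to long exact sequences. They commute with admissible functors and with the natural transformations between them.

Represent $P_N$ by a tilting module none of whose indecomposable summands vanishes in $\Tb$, and put
\[
  \sigma(N)=\ch_\gamma P_N\,/\,\ch_\gamma D.
\]
The denominator is positive by Lemma~\ref{L:F}(b). By Lemma~\ref{L:A}(b), $\sigma$ is a linear function on the Grothendieck group $K(\A)$. Call $N$ \emph{bounded} if $P$ is bounded for each composition factor $S_P$ of $N$. Then $P_N$ is bounded, since $S_P$ is a quotient of $\iota P$.

\begin{lemma}\label{L:sigma}
If $V\in\T$, $N\in\A$ and the $G$-module $M$ are bounded, then
\[
  \sigma(\iota V)=\ch_\gamma V,\qquad
  \sigma(V\otimes N)=\ch_\gamma V\cdot\sigma(N),\qquad
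  \J(M)=\sum_iv^i\sigma(\bh^iM).
\]
\end{lemma}

\begin{proof}
A bounded tilting module which vanishes in $\Tb$ is killed by $F$, and so by $\ch_\gamma$. The first two formulas follow, since $P_{\iota V}\cong D\otimes V$ and $P_{V\otimes N}\cong V\otimes P_N$ in $\Tb$.

Represent $M$ by a complex $V^\bullet$ of bounded tilting modules. By Lemma~\ref{L:split}(c), the complex $D\otimes V^\bullet$ is, in $\Tb$, the direct sum of a contractible complex and a complex $P^\bullet$ with zero differential. Applying $\iota$ gives $\iota P^i\cong D\otimes\bh^iM$. By Lemma~\ref{L:split}(a) we may also apply $F$, and this gives $FP^i\cong FD\otimes H^i(FV^\bullet)$. So $\sigma(\bh^iM)=\J(H^i(FV^\bullet))$, and Lemma~\ref{L:F}(c) finishes the proof.
\end{proof}

A bounded $T_x$ is a nonzero object of $\PP$ precisely when $x\in\Gamma$. Indeed, necessity follows from Theorem~\ref{T:known}(b) and Lemma~\ref{L:split}(a). Sufficiency follows from these and the fact that $\Gamma$ is a right cell, as in the proof of Proposition~\ref{P:eps}. We write $S_x$ for $S_{T_x}$, and identify its class $[S_x]$ with the basis element $x$ of Definition~\ref{D:}(c).

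Since $\Theta_sS_x$ is a quotient of $\iota\Theta_sT_x$, its composition factors are of the form $S_y$ with $T_y$ a summand of $D\otimes\Theta_sT_x$. So $y$ lies in a finite set which depends only on $x$. The multiplicity of $S_y$ is $\dim S_x(\Theta_sT_y)$, which is the multiplicity of $T_x$ in $\Theta_sT_y$. Theorem~\ref{T:known}(a) gives
\begin{equation}\label{E:wall}
  [\Theta_sS_x]=
  \begin{cases}
    0&\text{if $xs>x$,}\\
    2[S_x]+\sum_{y\in\Gamma,\ ys>y}\mu(x,y)[S_y]&\text{if $xs<x$.}
  \end{cases}
\end{equation}
Any given $y$ with a nonzero term in this sum gives a composition factor once $m$ and $p$ are large, and so it lies in the finite set just mentioned. Hence the sums defining $\beta_s$ are finite.

\begin{proposition}\label{P:par}
For fixed $w\in W^+$ and large $p$, we have $\sum_iv^i[\bh^iL_w]=\m_w$.
\end{proposition}

\begin{proof}
We use induction on $\ell(w)$. The case $w=1$ is Lemma~\ref{L:A}(a). Assume the result for $w$ and all shorter elements, and let $w<ws\in W^+$. If $\mu(x,y)\neq0$, then $\ell(x)-\ell(y)$ is odd. So~\eqref{E:rec} shows that $v^i$ occurs in $m_{w,x}$ only if
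\begin{equation}\label{E:par}
  i\equiv\ell(w)+\ell(x)+\ell(d)\pmod2.
\end{equation}
Call $\ell(x)$ modulo $2$ the parity of $S_x$, and put $N^i=\bh^iL_w$. Then all composition factors of $N^i$ have the same parity, and those of $N^{i-1}$ have the other parity.

Let $a\colon L_w\to\Theta_sL_w$ and $b\colon\Theta_sL_w\to L_w$ be the adjunction maps. As $ba=0$, they induce complexes
\[
  C_i\colon\qquad N^i\xrightarrow{\ a^i\ }\Theta_sN^i\xrightarrow{\ b^i\ }N^i,
\]
which we place in degrees $-1,0,1$. A composition series of $N^i$ gives a filtration of $C_i$ whose factors are the complexes $S_x\to\Theta_sS_x\to S_x$. If $xs>x$, such a factor has cohomology $S_x$ in degrees $\pm1$, by~\eqref{E:wall}. If $xs<x$, then the translation of $S_x$ to the wall is nonzero. So both adjunction maps are nonzero, and the cohomology lies in degree $0$ and has class $x\beta_s$. Thus the cohomology of the factors has the parity of $N^i$ in degrees $\pm1$, and the other parity in degree $0$. All connecting maps of the filtration therefore vanish, and
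\begin{equation}\label{E:Ci}
  \sum_jv^j[H^jC_i]=[N^i]\beta_s.
\end{equation}

Now put $Y=\ker b$ and $Q=Y/\im a$. The long exact sequence for $Y\subset\Theta_sL_w$ gives
\[
  0\longrightarrow\coker b^{i-1}\longrightarrow\bh^iY\longrightarrow\ker b^i\longrightarrow0.
\]
The map $\tilde a^i\colon N^i\to\bh^iY$ induced by $a$ lifts $a^i$, so it sends $\ker a^i$ into $\coker b^{i-1}$. These two objects have opposite parities. Hence $\ker\tilde a^i=\ker a^i$. The long exact sequence for $L_w\subset Y$ now gives
\[
  [\bh^iQ]=[\coker\tilde a^i]+[\ker\tilde a^{i+1}]=[H^1C_{i-1}]+[H^0C_i]+[H^{-1}C_{i+1}].
\]
By~\eqref{E:Ci} we obtain $\sum_iv^i[\bh^iQ]=\m_w\beta_s$. Comparing Theorem~\ref{T:known}(c) with~\eqref{E:rec} proves the result for $ws$. It also shows that $\m_{ws}$ does not depend on the choices made in the recursion.
\end{proof}

\section{Dependence on the highest weight}\label{S:Wt}

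Since $L(w\cdot\lambda)=\theta_0^\lambda L_w$, Lemma~\ref{L:sigma} and Proposition~\ref{P:par} give
\begin{equation}\label{E:almost}
  \J\bigl(L(w\cdot\lambda)\bigr)=\sum_{x\in\Gamma}m_{w,x}(v)\,\sigma(\theta_0^\lambda S_x).
\end{equation}
It remains to find the numbers $\sigma(\theta_0^\lambda S_x)$.

Any $\Z$-linear relation between admissible functors which holds on characters also holds on $K(\A)$. To see this, note that adjoint functors act on characters by transposed matrices, with respect to the basis of Weyl characters. So the adjoint relation holds on characters, and hence on isomorphism classes of tilting modules. The claim follows because the multiplicity of $S_P$ in $\Theta N$ is $\dim N(\Theta'P)$.

Let $\chi(\nu)$ be the Weyl character, for any $\nu\in X$. The group $W_a$ acts on the right on the characters of the principal block by $\chi(x\cdot0)y=\chi(xy\cdot0)$,and $\Theta_s$ acts as $1+s$. For $\nu\in X$ let $\tau_\nu$ be the operator $\chi(x\cdot0)\mapsto\chi(x\cdot\nu)$. For $\lambda\in\Lambda$, with stabilizer $W_\lambda$ in $W_a$, we have
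\begin{equation}\label{E:coh}
\begin{aligned}
  \tau_\lambda a&=\theta_0^\lambda a,&\qquad \theta_\lambda^0\theta_0^\lambda a&=\sum_{y\in W_\lambda}ay,\\
  \tau_{y\cdot\nu}\,a&=\tau_\nu(ay),& V\otimes\tau_\nu a&=\sum_{\kappa\in X}\dim V_\kappa\;\tau_{\nu+\kappa}\,a.
\end{aligned}
\end{equation}
The first line is~\cite[II.7.8]{Ja}, and the last equation is Brauer's formula. The equations on the left express $\tau_\nu$ in terms of admissible functors. Therefore the action of $W_a$ and the operators $\tau_\nu$ are defined, and satisfy~\eqref{E:coh}, on the subgroup of $K(\A)$ spanned by the $[S_P]$ with $P$ in the principal block.

Consider the following equations for a function $f$ on $X$:
\begin{equation}\label{E:eig}
  \sum_\kappa c_\kappa f(\nu+\kappa)=\Bigl(\sum_\kappa c_\kappa\exp\bigl(\langle\kappa,\gamma\rangle/p\bigr)\Bigr)f(\nu),\qquad\text{where $(c_\kappa)\in\Z[X]^W$.}
\end{equation}
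The ring $\Z[X]$ is free over $\Z[X]^W$, with a basis consisting of weights $\nu_1,\dots,\nu_{|W|}$, see~\cite{St2}. We may take $\nu_1=0$.

\begin{lemma}\label{L:exp}
\begin{itemize}
\item[(a)] The solutions of~\eqref{E:eig} are the functions $\nu\mapsto\Sigma(\xi_\nu)$ with $\Sigma\in\HH_\gamma$. An element of $\HH_\gamma$ is determined by its values at the points $\xi_{\nu_j}$, and these values are arbitrary.
\item[(b)] Let $n\geq1$ be a constant, and let $f$ be defined on the weights of norm at most $(n+1)p$. Suppose that~\eqref{E:eig} holds, wherever its terms are defined, for $(c_\kappa)$ in a certain finite set depending only on $R$. Then there is $\Sigma\in\HH_\gamma$ with $f(\nu)=\Sigma(\xi_\nu)$ for all $\nu$ of norm at most $np$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By freeness, the solutions correspond bijectively to their values at the $\nu_j$. For $\Sigma\in\HH_\gamma$, Taylor's formula shows that $\nu\mapsto\Sigma(\xi_\nu)$ is a solution. Each $\Sigma$ is a sum of polynomials multiplied by exponentials $\exp\langle\xi,\gamma'\rangle$ with $\gamma'\in W\gamma$. When $p$ is large compared with $h$, distinct $\gamma'$ give distinct characters $\nu\mapsto\exp(\langle\nu,\gamma'\rangle/p)$ of $X$. So the map from $\HH_\gamma$ to the solution space is injective, and both spaces have dimension $|W|$.

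(b) Express the weights $\nu_j\pm\omega$, with $\omega$ a fundamental weight, in terms of the basis. The coefficients form the required finite set. For these coefficients, \eqref{E:eig} determines the values $f(\nu\pm\omega+\nu_j)$ from the values $f(\nu+\nu_j)$. Choose $\Sigma$ to agree with $f$ at the $\nu_j$. Each weight $\nu$ is joined to $0$ by steps $\pm\omega$ which stay within a fixed distance of the segment $[0,\nu]$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorems~\textup{\ref{T:Sigma}} and~\textup{\ref{T:main}}]
Recall that the system~\eqref{E:Sigma} does not involve $p$. So we may use a different large prime for each finite part of it.

\textsc{Existence for finite subsystems.} Let $x$ range over a finite subset of $\Gamma$, let $p$ be large, and put $f_x(\nu)=\sigma(\tau_\nu[S_x])$. A fixed element of $\Z[X]^W$ is a combination of characters of bounded tilting modules. So $f_x$ satisfies~\eqref{E:eig} on bounded weights, by~\eqref{E:coh} and Lemma~\ref{L:sigma}. Choose $n$ so that $\Lambda$, the $\nu_j$ and all the $s\cdot\nu_j$ have norm at most $np$. By Lemma~\ref{L:exp}(b) there are $\Phi_x\in\HH_\gamma$ with $f_x(\nu)=\Phi_x(\xi_\nu)$ for these weights.

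By~\eqref{E:coh} we have $f_x(s\cdot\nu)=\sigma\bigl(\tau_\nu([\Theta_sS_x]-[S_x])\bigr)$. So~\eqref{E:wall} shows that the $\Phi_x$ satisfy each equation~\eqref{E:Sigma} whose indices lie in our subset, first at the points $\xi_{\nu_j}$, and hence identically.

Since $S_d=\iota k$, the number $f_d(\nu)$ is the value of $\ch_\gamma$ on $\chi(\nu)$. Thus $\Phi_d$ is $W$-antisymmetric and $\Phi_d(\rho/p)=1$. It follows that $A_\gamma(\rho/p)\neq0$ and $\Phi_d=A_\gamma/A_\gamma(\rho/p)$. So the functions $A_\gamma(\rho/p)\Phi_x$ solve any prescribed finite part of the system, with the required value at~$d$.

\textsc{Uniqueness.} Fix $x\in\Gamma$. Suppose that functions $\Psi_y\in\HH_\gamma$, with $\Psi_d=0$, satisfy the equations~\eqref{E:Sigma} indexed by a large finite subset of $\Gamma$. We show that $\Psi_x=0$. All objects used below are bounded in terms of $x$ alone, and the subset is taken large enough to cover them. Choose a large prime $p$.

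Define a linear map $\psi$ by $\psi([S_y])=\Psi_y$. By~\eqref{E:Sigma} and~\eqref{E:wall}, we have $\psi(ay)(\xi)=\psi(a)(y\xi)$ for bounded classes $a$ and for $y$ in a fixed finite subset of $W_a$. The characters of the principal block are spanned by the $\chi(0)y$, and $\psi([\iota k])=0$. Hence $\psi([\iota V])=0$ for all bounded tilting modules $V$ in the principal block. For any bounded class $b\in K(\A)$ put
\[
  \varphi(b)=\sum_{\lambda\in\Lambda}\frac1{|W_\lambda|}\,\psi(\theta_\lambda^0b)(\xi_\lambda).
\]
Then $\varphi([\iota V])=0$ for every bounded $V\in\T$. Writing $\nu=y\cdot\lambda$ and using~\eqref{E:coh}, we also find that
\[
  \varphi(\tau_\nu[S_x])=\frac1{|W_\lambda|}\sum_{y'\in W_\lambda}\Psi_x(yy'\xi_\lambda)=\Psi_x(\xi_\nu).
\]
By Lemma~\ref{L:A}(b), the class $D\otimes\tau_{\nu_j}[S_x]$ is a combination of classes $[\iota P]$ with $P$ bounded. Therefore, by~\eqref{E:coh} and Lemma~\ref{L:exp}(a),
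\[
  0=\varphi\bigl(D\otimes\tau_{\nu_j}[S_x]\bigr)=\sum_\kappa\dim D_\kappa\,\Psi_x(\xi_{\nu_j+\kappa})=\ch_\gamma D\cdot\Psi_x(\xi_{\nu_j})
\]
for all $j$. As $\ch_\gamma D>0$, we conclude that $\Psi_x=0$.

\textsc{Conclusion.} Every finite subsystem has a solution with value $A_\gamma$ at $d$. For each $x$, all such solutions of all sufficiently large subsystems have the same value $\Sigma_x$ at $x$. Each equation has finitely many terms, so the family $(\Sigma_x)$ solves the whole system. This proves Theorem~\ref{T:Sigma}. It also shows that $\Sigma_x=A_\gamma(\rho/p)\Phi_x$ for large $p$. Since $\sigma(\theta_0^\lambda S_x)=\Phi_x(\xi_\lambda)$, the formula of Theorem~\ref{T:main} follows from~\eqref{E:almost}. Nonnegativity follows from Proposition~\ref{P:par}. Finally, there are finitely many nilpotent orbits, so one bound on $p$ serves for all $e$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{T:finite}}]
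Write the highest weight as $\nu+p\nu'$, with $\nu$ restricted. As a $\g$-module, $L(\nu+p\nu')$ is the sum of $\dim L(\nu')$ copies of $L(\nu)$. For large $p$, this dimension and the character of $L(\nu)$ are given by Lusztig's formula and Steinberg's theorem. Also $L(\nu)=L(w\cdot\lambda)$, where $wC$ lies in the box given by $0<\langle\xi,\alpha^\vee\rangle<1$ for all simple roots $\alpha$. There are at most $|W|$ such $w$. The table lists, for these $w$ and for each orbit, the nonzero $m_{w,x}$ and the corresponding $\Sigma_x$.

Each $\Sigma_x$ is a finite piece of data. Indeed, for generic $z$ the space $\HH_\gamma$ has a basis of functions $q(u\xi)\exp\langle u\xi,\gamma\rangle$, where $u\in W$ and the $q$ are rational polynomials which do not depend on $z$ (harmonic polynomials for the stabilizer of $\gamma$). In this basis, \eqref{E:Sigma} is a linear system whose coefficients are Laurent polynomials over $\Q$ in the numbers $\exp\langle\alpha,z\rangle$, for $\alpha\in R$. By Theorem~\ref{T:Sigma}, the $|W|$ coordinates of $\Sigma_x$ are rational functions of these numbers. Generic $z$ suffices because $\J$ is continuous in $z$.

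Theorem~\ref{T:main} and Lemma~\ref{L:read} now give the blocks of size less than $p$, with their $Z$-weights. The character then gives the $Z$-weights of the blocks of size $p$.

Finally, let $t+e$ be the Jordan decomposition of an element of $\g$. If $e=0$, the character suffices. Otherwise $Z$ is a maximal torus of the centralizer of $e$, so we may assume that $t$ lies in the Lie algebra of $Z$. Then $t$ acts on each block $B$ by the scalar determined by $\nu(B)$.
\end{proof}

\section{Examples and unipotent elements}\label{S:Ex}

If $e$ is regular, then $\Gamma=\{1\}$ and each $\beta_s$ is multiplication by $v+v^{-1}$. For $\xi_\lambda\in C$, Theorem~\ref{T:main} becomes $\J(L(w\cdot\lambda))=m_{w,1}(v)\,\J(L(\lambda))$. Here~\eqref{E:rec} is the recursion for the intersection cohomology Poincar\'e polynomials of Schubert varieties in the affine Grassmannian; compare~\cite{BFRSW,Gru}.

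Next let $G=\SL_n$ with $n\geq3$, and let $e$ have type $(n-1,1)$. Index the simple reflections modulo $n$. The canonical cell consists of the elements $x_j=s_0s_1\cdots s_j$ and $x_{-j}=s_0s_{-1}\cdots s_{-j}$, for $j\geq0$. We have $d=x_0$, since $n_{1,s_0}=v$. The only $s$ with $x_js<x_j$ is $s_j$, and $x_j\beta_{s_j}=x_{j-1}+x_{j+1}$. Now~\eqref{E:rec} gives Table~\ref{Tab}.

To find the numerators, extend the usual coordinates by $\xi_{i+n}=\xi_i-1$, so that $s_i$ interchanges $\xi_i$ and $\xi_{i+1}$. Let $\langle\xi,z\rangle=c\,\xi_n$ with $c\neq0$. Up to a scalar, $A_\gamma$ is
\[
  A(\xi_1,\dots,\xi_n)=b_1+\dots+b_n,\qquad\text{where}\quad
  b_i=\exp(c\,\xi_i)\,\frac{\prod_{j<l}\sin\pi(\xi_j-\xi_l)}{\prod_{l\neq i}\sin\pi(\xi_i-\xi_l)}.
\]
Putting $q=(-1)^{n-1}\exp c$, we have
\begin{align*}
  A(\xi_2,\dots,\xi_{n+1})&=q^{-1}b_1-b_2-\dots-b_n,\\
  A(\xi_0,\dots,\xi_{n-1})&=-b_1-\dots-b_{n-1}+qb_n,\\
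  A(s_0\xi)&=q^{-1}b_1-b_2-\dots-b_{n-1}+qb_n.
\end{align*}
The third function is the sum of $A$ and the first two. Shifting the indices shows that the functions $A(\xi_{j+1},\dots,\xi_{j+n})$ satisfy~\eqref{E:Sigma}. So they are the $\Sigma_{x_j}$, up to a common scalar. Hence the quotient attached to $x_j$ in Theorem~\ref{T:main} is $\J(L(\lambda^{(j)}))$, where $\lambda^{(j)}$ is regarded as a weight of $\GL_n$ whose degree is $jp$ less than that of $\lambda$. For a given $Z$-weight, this change of degree alters the parity of the $h$-weights by $jn$. The rule stated after Table~\ref{Tab} now follows from Lemma~\ref{L:read} and~\eqref{E:par}.

Finally, consider the unipotent element $u=\phi\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Its Jordan partition can differ from that of $e$; for example, $e$ acts as zero on a Frobenius twist. Our polynomials give a criterion for the two to agree.

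\begin{proposition}\label{P:u}
In the setting of Theorem~\textup{\ref{T:main}}, suppose that $m_{w,x}$ is constant for all $x\in\Gamma$. Then $u$ and $e$ have the same Jordan partition on $L(w\cdot\lambda)$.
\end{proposition}

\begin{proof}
Represent the restriction of $L(w\cdot\lambda)$ to $\SL_2$ by a minimal complex $U^\bullet$ of tilting modules. No component of its differential is an isomorphism between indecomposables, so $F$ kills the differential. By hypothesis, all blocks of size less than $p$ on $L(w\cdot\lambda)$ have centre~$0$. So the proof of Lemma~\ref{L:F}(c) shows that $FU^i=0$ for $i\neq0$. The summands of these $U^i$ therefore have highest weights at least $p-1$, and so they are free for $u$ as well as for $e$. Thus, for both elements, the blocks of size less than $p$ are those on $U^0$. On a tilting $\SL_2$-module the two partitions agree.
\end{proof}

We end with a question whose positive answer should extend Theorem~\ref{T:main} to all unipotent elements.

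\begin{problem}
Let $p$ be large and let $L$ be irreducible. Is the restriction of $L$ to the restricted Lie algebra $d\phi(\mathfrak{sl}_2)$ always the direct sum of a semisimple module and a projective module? In particular, is each $m_{w,x}(v)$ the character of a representation of $\SL_2(\mathbb C)$?
\end{problem}

\end{document}
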